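# Lefschetz theorems for arbitrary complete intersections: the Hessian and a linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let A be an Artinian complete intersection of forms of equal degree in characteristic zero, with socle degree c. We prove that A has the strong Lefschetz property in degree one, that is, its dual form has nonzero Hessian. We also prove that a general linear form is injective on A in all degrees up to c/10. The previously known range did not grow with the number of variables. For generators of arbitrary degrees, we show that the weak Lefschetz property holds up to a relative error in rank that tends to zero as c grows. Finally, we settle the remaining case, cubics, of Beauville's problem on the variation of hyperplane sections.

## 1. Introduction

Let k be a field of characteristic zero, let n ≥ 2, and let
$$A=R/(f_1,\dots,f_n),\qquad R=k[x_1,\dots,x_n],$$
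where the $f_i$ form a regular sequence of forms of degrees $2\le d_1\le\dots\le d_n$. Put
$$e_i=d_i-1,\qquad c=e_1+\dots+e_n,\qquad h_i=\dim A_i,\qquad V=A_1 .$$
We call A *equigenerated* if all $d_i$ equal a common value d. Fix an isomorphism $\int:A_c\to k$. The *dual form* (or associated form) of A is
$$F(y)=\int (y_1x_1+\dots+y_nx_n)^c .$$

Let ℓ be a general linear form. A long-standing conjecture (see [RRR]) says that A has the strong Lefschetz property (SLP): the map $\ell^{c-2a}:A_a\to A_{c-a}$ is bijective for $a\le c/2$. This would imply the weak Lefschetz property (WLP): the map $\ell:A_a\to A_{a+1}$ is injective for $a<c/2$.

### Previous results

The SLP holds for monomial, and hence for general, complete intersections [St, W]. It is also known for special families, such as the binary tree built from power sums by Harima, Isogawa and Watanabe [HIW]. For *arbitrary* complete intersections, the best results I know are the following.

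* **WLP.** It holds for n ≤ 3 [HMNW], for at most five quadrics [AR], and for four forms of equal degree at most 5 [BMMN1]. For equigenerated A in five or more variables, Boij, Migliore, Miró-Roig and Nagel [BMMN2] recently proved injectivity on $A_a$ for $a\le\frac32(d-1)$, improving [AR, BM].
* **SLP in degree one.** This is the bijectivity of $\ell^{c-2}:A_1\to A_{c-1}$, and it is equivalent to the nonvanishing of the Hessian of F [MW]. It holds for n ≤ 4 by Gordan and Noether [GN], and for five quadrics by Bricalli, Favale and Pirola [BFP]. For recent criteria, see [DIN, Wa].

### New results

None of the following theorems makes any genericity assumption on the $f_i$.

**Theorem A.** *Suppose that A is equigenerated, or more generally that*
$$\sum_{i<n}(d_{n-1}-d_i)<d_{n-1}.\tag{1}$$
*Then $\ell^{c-2}:A_1\to A_{c-1}$ is bijective. Equivalently, F has nonzero Hessian.*

In particular, the Jacobian ring of every smooth hypersurface of degree at least 3 has the SLP in degree one. The same method shows that for equigenerated A the log canonical threshold of F is $n/c$, the largest possible value (Proposition 3.2).

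**Theorem B.** *For every A, the map $\ell:A_a\to A_{a+1}$ is injective for $a\le n(d_1-1)/10$. For equigenerated A, it is thus injective for $a\le c/10$.*

In the equigenerated case this is one fifth of the conjectured range, uniformly in n and d. The bound exceeds $\frac32(d-1)$ once n > 15.

**Theorem C.** *For every A and all $0\le a\le b\le c$,*
$$\operatorname{rank}\big(\ell^{b-a}:A_a\to A_b\big)\ \ge\ h_a\,\frac{h_b+\dots+h_c}{h_a+\dots+h_c}.$$

Take b = a+1 and use duality. In every degree, ℓ then has at least $1-\varepsilon$ times the maximal possible rank, where $\varepsilon=2\max_i h_i/\dim A$. The numbers $h_i/\dim A$ form the distribution of a sum of n independent uniform random variables. Hence $\varepsilon\le 2/d_n$, and $\varepsilon=O(n^{-1/2})$ by the Kolmogorov–Rogozin inequality. So ε tends to 0 as c → ∞, uniformly over all complete intersections.

**Theorem D.** *For every complete intersection of n ≥ 6 quadrics, $\ell:A_2\to A_3$ is injective. In particular, every complete intersection of six quadrics has the WLP.*

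The kernel was known to have dimension at most one [MN].

Beauville [Be] asked whether the hyperplane sections of every smooth hypersurface $X\subset\mathbb P^m$ of degree δ ≥ 3 vary maximally in moduli. For m ≥ 4, he showed that this holds exactly when ℓ is injective from degree δ−1 to degree δ of the Jacobian ring. The answer is positive for δ ≥ 4, and for cubics with m ≤ 4 (see [BMMN2]). Theorem D gives the remaining case: **the hyperplane sections of every smooth cubic in $\mathbb P^m$, m ≥ 5, have maximal variation.**

I do not prove the full WLP or SLP conjecture.

### Sources of the methods

Theorem A combines the Gordan–Noether identity with a new inequality for valuations. Theorems B–D start by differentiating the equation ℓg = 0 with respect to ℓ, a device familiar from the Grauert–Mülich theorem and from [AR, BFP]. The main new step is the doubling inequality of Lemma 6.1.

We also need a weak form of the Eisenbud–Green–Harris conjecture. Section 4 proves it using the matrix factorizations of Herzog, Ulrich and Backelin [HUB]. This also gives the Sperner property for A, which [HWW] deduced from that conjecture. I recall a 2026 announcement by OpenAI of a proof of the conjecture in characteristic zero, using commuting linear forms with coefficients in a division algebra. I cannot supply a verified reference, and nothing here depends on it. Section 4 is an elementary version of that idea, and I claim no priority for it.

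## 2. Preliminaries

All the statements are unaffected by extending k. Put $K=k(y_1,\dots,y_n)$ and $A_K=A\otimes K$. From now on
$$\ell=y_1x_1+\dots+y_nx_n\in A_K .$$
Its powers have the same ranks as those of a general linear form of A. We have $\ell^c\ne0$, because c-th powers span $R_c$. Derivations of the coefficient field act coefficientwise. In particular, $\partial_i=\partial/\partial y_i$ satisfies $\partial_i\ell=x_i$.

**Lemma 2.1.** *Let $U\subset V$ have dimension p, and let $0\ne g\in A_j$ satisfy Ug = 0.*

*(a) We have $j\ge e_1+\dots+e_p$.*

*(b) If U contains a nonzerodivisor on $R/(f_1,\dots,f_{n-1})$, then $c-j\le(n-p)e_{n-1}$.*

*Proof.* By Gorenstein duality $gA_{c-j}\neq0$, so $(A/UA)_{c-j}\ne0$. Let $\bar R=R/(U)$, a polynomial ring in n−p variables.

The ideal $(f_1,\dots,f_{p+i})\bar R$ has height at least i. By prime avoidance, $(f_1,\dots,f_n)\bar R$ contains a regular sequence of degrees $d_{p+1},\dots,d_n$. Hence $c-j\le e_{p+1}+\dots+e_n$, which is (a).

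In case (b), the ideal $(f_1,\dots,f_{n-1})\bar R$ already has finite colength. It therefore contains a regular sequence of n−p forms of degree $d_{n-1}$. ∎

## 3. The Hessian

### An inequality for valuations

Let $L\supset k$ be a field with a discrete valuation v that is trivial on k. Let $\mathcal O$ be its valuation ring, π a uniformizer and κ the residue field. For an element of $A\otimes L$, let v be the least valuation of its coordinates in a k-basis of A.

Let $\lambda\in V\otimes L$ satisfy $\lambda^c\ne0$, and put $\nu_j=v(\lambda^j)$ for $0\le j\le c$. Let Θ be a finite set of k-derivations of L such that $v(\theta z)\ge v(z)$ for all θ ∈ Θ and z ∈ L. Assume that
$$T=\sum_{\theta\in\Theta}\mathcal O\,\theta(\lambda)\subset V\otimes L$$
has rank n. By the theory of elementary divisors, there are a basis $u_1,\dots,u_n$ of $V\otimes\mathcal O$ and integers $w_1\le\dots\le w_n$ such that
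$$T=\bigoplus_i\mathcal O\,\pi^{w_i}u_i .$$
Let $U_p\subset V\otimes\kappa$ be the span of the reductions of $u_1,\dots,u_p$.

**Lemma 3.1.** *If $U_p$ kills no nonzero element of $A_j\otimes\kappa$, then $\nu_{j+1}\le\nu_j+w_p$. Consequently*
$$\nu_c\le e_1w_1+\dots+e_nw_n.\tag{2}$$

*Proof.* We have $\theta(\lambda^{j+1})=(j+1)\theta(\lambda)\lambda^j$. It follows that $v(u\lambda^j)\ge\nu_{j+1}$ for every u ∈ T.

The reduction of $\pi^{-\nu_j}\lambda^j$ is a nonzero element of $A_j\otimes\kappa$. By hypothesis, $v(u_i\lambda^j)=\nu_j$ for some i ≤ p. Taking $u=\pi^{w_i}u_i$ gives
$$\nu_{j+1}\le\nu_j+w_i\le\nu_j+w_p .$$

By Lemma 2.1(a) over κ, this applies whenever $e_1+\dots+e_{p-1}\le j<e_1+\dots+e_p$. Summing over j and using $\nu_0=0$ gives (2). ∎

### Proof of Theorem A

We have
$$\partial_iF=c\int x_i\ell^{c-1},\qquad \partial_i\partial_jF=c(c-1)\int x_ix_j\ell^{c-2}.$$
So the two assertions of the theorem are equivalent. Suppose that the Hessian vanishes.

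**Step 1: the Gordan–Noether identity.** The partial derivatives of F are algebraically dependent. Choose a nonzero homogeneous polynomial P of least degree with $P(\nabla F)=0$. Put $\alpha_i=P_i(\nabla F)$, where $P_i$ is the i-th partial derivative of P. The $\alpha_i$ are forms in y of a common degree D. By minimality, they are not all zero.

Let $\delta=\sum\alpha_i\partial_i$. Differentiating $P(\nabla F)=0$ gives $\delta(\partial_jF)=0$ for all j, and hence $\delta\alpha_i=0$ for all i. Euler's formula for P gives δF = 0.

Thus δ is locally nilpotent, and $\exp(t\delta)$ is the k[t]-automorphism $y\mapsto y+t\alpha(y)$ of k[t][y]. It fixes F and every $\partial_jF$. Its Jacobian determinant is a unit, and so equals 1, its value at t = 0. Put
$$\alpha=\sum\alpha_ix_i,\qquad \lambda=\ell+t\alpha,\qquad M=(\partial_j\alpha_i)_{i,j}.$$
By Gorenstein duality, what we have shown reads
$$\lambda^c=\ell^c,\qquad\lambda^{c-1}=\ell^{c-1},\qquad\det(1+tM)=1,\qquad M\alpha=0.\tag{3}$$

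**Step 2: the valuation at t = ∞.** Take L = K(t) and $v=-\deg_t$, so that κ = K. Take $\Theta=\{\partial_1,\dots,\partial_n,\,t\,\partial/\partial t\}$. None of these derivations raises the degree in t. By (3),
$$\nu_{c-1}=\nu_c=0 .$$

The lattice T is generated by $T_0=(1+tM)\mathcal O^n$ and tα. The elementary divisor exponents of $T_0$ sum to zero, since its determinant is 1. Moreover $t\alpha\notin T_0$, because $(1+tM)^{-1}t\alpha=t\alpha\notin\mathcal O^n$. Thus $T_0\subsetneq T\subset t\,\mathcal O^n$, which gives
$$w_1+\dots+w_n\le-1,\qquad w_i\ge-1 .\tag{4}$$

If A is equigenerated, (2) now gives $0=\nu_c\le-(d-1)$, a contradiction.

**Step 3: unequal degrees.** Let p be the number of $w_i$ equal to −1. Let q be the number of positive $w_i$, and let W be their sum. By (4), $W\le p-1$. Put $s=e_1+\dots+e_p>0$. Lemmas 2.1(a) and 3.1 give
$$\nu_s\le-s.\tag{5}$$

Euler's formula gives $\ell=\sum_j y_j\partial_j\lambda-Dt\alpha\in T$. So the coefficient of $u_i$ in ℓ has valuation at least $w_i$. Reducing modulo π, we find $\ell\in U_{n-q}$. Since ℓ is a nonzerodivisor modulo $(f_1,\dots,f_{n-1})$, Lemma 2.1(b) applies to $U_r$ for every $r\ge n-q$.

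For j < c, put $i=\lceil (c-j)/e_{n-1}\rceil$. Lemma 3.1 then gives
$$\nu_{j+1}-\nu_j\le\begin{cases}w_{n-i+1}&\text{if } i\le q,\\ w_{n-q}\le 0&\text{if } i>q.\end{cases}$$

If q = 0, this yields $\nu_s\ge\nu_c=0$, contradicting (5). So q ≥ 1, and therefore p ≤ n−1 and s ≤ c−1.

Sum the inequalities over $s\le j\le c-2$. Each positive $w_i$ occurs at most $e_{n-1}$ times, and $w_n$ occurs at most $e_{n-1}-1$ times. Hence
$$s\le\nu_{c-1}-\nu_s\le e_{n-1}W-w_n\le e_{n-1}(p-1)-1 .$$
This says that $\sum_{i\le p}(e_{n-1}-e_i)\ge e_{n-1}+1=d_{n-1}$, contradicting (1). ∎

### Singularities of the dual form

The next result strengthens Fedorchuk's theorem [Fe] that F is semistable for equigenerated A.

**Proposition 3.2.** *The log canonical threshold of F on $\mathbb A^n$ is at least $1/(d_n-1)$. For equigenerated A it equals $1/(d-1)=n/c$.*

*Proof.* We may assume that k is algebraically closed. Let E be a prime divisor on a smooth variety mapping birationally to $\mathbb A^n$, and let $v=\operatorname{ord}_E$ on L = K. Choose local coordinates $z_1,\dots,z_n$ at a general point of E, with $E=\{z_1=0\}$. Apply Lemma 3.1 with λ = ℓ and
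$$\Theta=\{z_1\partial/\partial z_1,\ \partial/\partial z_2,\dots,\partial/\partial z_n\}.$$
All the $w_i$ are nonnegative. Their sum is $1+v(\det\partial y/\partial z)$, the log discrepancy of E. By (2), $v(F)\le(d_n-1)\sum w_i$, which is the lower bound. Blowing up the origin gives the upper bound n/c. ∎

## 4. Ideals grow at least as fast as A

Let $Q=k[t_1,\dots,t_n]/(t_1^{d_1},\dots,t_n^{d_n})$. A product of chains has the normalized matching property [An, Chapter 4]. In algebraic terms: for every monomial ideal $J\subset Q$, the ratio $\dim J_i/\dim Q_i$ is nondecreasing for $0\le i\le c$.

**Proposition 4.1.** *For every homogeneous ideal $J\subset A$, the ratio $\dim J_i/h_i$ is nondecreasing for $0\le i\le c$.*

*Proof.* We may assume that k is algebraically closed. We first show that every form f of degree d has a d-th root that is a matrix of linear forms.

Write $f=\sum_{j=1}^sL_j^d$ with $L_j$ linear. Let ζ be a primitive d-th root of unity. Choose d×d matrices X and Y with $X^d=Y^d=1$ and $YX=\zeta XY$. On $(k^d)^{\otimes s}$ put
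$$C_j=Y^{\otimes(j-1)}\otimes X\otimes1^{\otimes(s-j)} .$$
Then $C_j^d=1$, and $C_jC_i=\zeta C_iC_j$ for i < j. The q-binomial theorem at q = ζ gives $(\sum L_jC_j)^d=f\cdot1$.

Do this for each $f_i$ and take the tensor product of the underlying spaces. We obtain a finite-dimensional space E ≠ 0 and commuting R-linear endomorphisms $T_1,\dots,T_n$ of $R\otimes E$, of degree one, with $T_i^{d_i}=f_i$.

Let $t_i$ act by $T_i$. The sequence $t_1^{d_1},\dots,t_n^{d_n}$ is regular on $R\otimes E$, with finite-dimensional quotient $A\otimes E$. So $R\otimes E$ is a finitely generated free graded $k[t_1,\dots,t_n]$-module. Its Hilbert series shows that its generators all have degree zero. Therefore
$$A\otimes E\cong Q^{\oplus\dim E}\tag{6}$$
as graded Q-modules.

The entries of each $T_i$ lie in R, so $J\otimes E$ is a graded Q-submodule. Its initial submodule, for any monomial order, is a direct sum of monomial ideals of Q and has the same Hilbert function. Apply the normalized matching property to each summand and add. ∎

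**Corollary 4.2 (Sperner property).** *Every ideal J of A is generated by at most $\max_i h_i$ elements.*

*Proof.* We may again assume that k is algebraically closed. Let $\mathfrak m$ be the maximal ideal of A. The operator $T=\sum T_i$ maps $J\otimes E$ into $\mathfrak mJ\otimes E$. Its kernel and cokernel on $J\otimes E$ have the same dimension, so
$$\dim(J/\mathfrak mJ)\cdot\dim E\le\dim\ker(T|_{J\otimes E})\le\dim\ker(T|_{A\otimes E}).$$
By (6) and Stanley's theorem for Q [St], the right side equals $\max_i h_i\cdot\dim E$. ∎

## 5. Proofs of Theorems C and D

Fix a. For i ≥ a put
$$N_i=\ell^{\,i-a}(A_K)_a\cap\ker\ell,\qquad r_i=\dim_K\ell^{\,i-a}(A_K)_a .$$
Then $\dim N_i=r_i-r_{i+1}$, so $r_b=\sum_{i\ge b}\dim N_i$.

**Lemma 5.1.** *The space $N=\bigoplus_{i\ge a}N_i$ is an ideal of $A_K$ of dimension $h_a$.*

*Proof.* The dimension is $r_a=h_a$. An element of $N_{a+m}$ has the form $\ell^mg$, with $g\in(A_K)_a$ and $\ell^{m+1}g=0$. Applying $\partial_j$ to this equation gives
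$$(m+1)\,x_j\ell^mg=-\ell^{m+1}\partial_jg .$$
The left side is killed by ℓ, so $x_j\ell^mg\in N_{a+m+1}$. ∎

*Proof of Theorem C.* By Proposition 4.1 over K, the ratio $\dim N_i/h_i$ is nondecreasing. Its average over i ≥ b, with weights $h_i$, is therefore at least its average over i ≥ a. That is,
$$\frac{r_b}{h_b+\dots+h_c}\ge\frac{h_a}{h_a+\dots+h_c}.\qquad∎$$

*Proof of Theorem D.* Suppose that $0\ne g\in(A_K)_2$ and ℓg = 0. The algebra $C=A_K/(0:g)$ is Gorenstein of socle degree $b=n-2\ge4$. Lemma 5.1 with a = 2 gives
$$\dim C=\dim gA_K\le h_2=\binom{b+2}2 .$$
By Lemma 2.1(a), at most two independent linear forms kill g. Since ℓ kills g, the dimension of $C_1$ is b or b+1.

Suppose $\dim C_1=b$. Then C is a quotient of a complete intersection of b quadrics with the same socle degree, so it equals that complete intersection. Hence $\dim C=2^b>\binom{b+2}2$, a contradiction.

Suppose $\dim C_1=b+1$. Then also $\dim C_{b-1}=b+1$. By Macaulay's theorem [BH, §4.2], if $\dim C_j\le j+1$ for some j ≥ 1, then $\dim C_i\le i+1$ for all i ≥ j. So $\dim C_j\ge j+2$ for $2\le j\le b-1$, and
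$$\dim C\ge2+(b+1)+\sum_{j=2}^{b-1}(j+2)=\binom{b+2}2+b-3 .$$
This is again a contradiction.

Since the socle of A lies in degree c, injectivity in one degree implies injectivity in all lower degrees. For n = 6 this gives the WLP. ∎

## 6. Proof of Theorem B

From an element of the kernel of ℓ we construct a standard graded algebra. Its Hilbert function is small, but grows with at least twice the logarithmic rate of that of A. In low degrees this contradicts Macaulay's theorem.

### The doubling inequality

**Lemma 6.1.** *Suppose that ℓ is not injective on $(A_K)_a$, and put $H_p=h_a+\dots+h_{a+p}$. Then there is a standard graded K-algebra whose Hilbert function $S_p$ satisfies, for all p ≥ 0,*
$$\frac{S_{p+1}}{S_p}\ge\Big(\frac{H_{p+1}}{H_p}\Big)^2,\qquad 1\le S_p\le\frac{H_p^2}{H_{c-a}} .$$

*Proof.* Choose $0\ne g\in(A_K)_a$ with ℓg = 0. Let $J^{(q)}$ be the ideal of $A_K$ generated by the derivatives $\partial^\beta g$ with $|\beta|\le q$. Put $J^{(q)}=0$ for q < 0.

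Let $B=K[x_1,\dots,x_n,\xi_1,\dots,\xi_n]$, bigraded by the degrees in x and ξ. For $P=\sum P_\beta(x)\xi^\beta$, put $P*g=\sum P_\beta\,\partial^\beta g$. Let $I_{p,q}$ be the kernel of the K-linear surjection
$$B_{p,q}\to J^{(q)}_{a+p}\big/J^{(q-1)}_{a+p},\qquad P\mapsto P*g .$$

*The sum $I=\bigoplus I_{p,q}$ is an ideal.* It is clearly stable under multiplication by $x_i$. For $P\in I_{p,q}$, we have
$$(\xi_iP)*g=\partial_i(P*g)-(\partial_iP)*g\in J^{(q)},$$
where $\partial_iP$ is obtained by differentiating the coefficients of P. Hence $\xi_iP\in I_{p,q+1}$.

*A symmetry.* Let $\Delta=\sum x_i\,\partial/\partial\xi_i$. Applying $\partial^\beta$ to ℓg = 0 shows that
$$\ell\,(P*g)=-(\Delta P)*g\qquad\text{for all }P\in B .$$
Hence $\ell J^{(q)}\subset J^{(q-1)}$ for all q, and then $\Delta I_{p,q}\subset I_{p+1,q-1}$.

The operator Δ is the raising operator of the standard $\mathfrak{sl}_2$-action on B. So $\Delta^{q-p}:B_{p,q}\to B_{q,p}$ is bijective for p ≤ q. Writing $\gamma_{p,q}=\dim(B/I)_{p,q}$, we obtain
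$$\gamma_{p,q}\ge\gamma_{q,p}\qquad(p\le q).\tag{7}$$

*The algebra.* Put
$$\Sigma(p,q)=\sum_{i\le p,\ j\le q}\gamma_{i,j}=\sum_{i=0}^p\dim J^{(q)}_{a+i},\qquad S_p=\Sigma(p,p).$$
Adjoin to B/I two variables, of bidegrees (1,0) and (0,1). The sum of the components of bidegree (p,p) is then a standard graded algebra with Hilbert function $S_p$. Clearly $1\le S_p\le H_p$.

Let $\rho=H_{p+1}/H_p$. Proposition 4.1, applied to the ideal $J^{(q)}$, gives $\Sigma(p+1,q)\ge\rho\,\Sigma(p,q)$. Inequality (7) gives $\Sigma(p,p+1)\ge\Sigma(p+1,p)$. Therefore
$$S_{p+1}\ge\rho\,\Sigma(p,p+1)\ge\rho\,\Sigma(p+1,p)\ge\rho^2S_p .$$
So $S_p/H_p^2$ is nondecreasing. For $p\ge c-a$ it is at most $1/H_{c-a}$, which proves the upper bound for all p. ∎

We use the following form of Macaulay's theorem. If $S_p$ is the Hilbert function of a standard graded algebra, and p, r ≥ 1 are integers, then
$$S_p\le\binom{p+r}{p}\quad\Longrightarrow\quad S_{p+1}\le\Big(1+\frac r{p+1}\Big)S_p.\tag{8}$$
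Indeed, under the hypothesis, Macaulay's bound for $S_{p+1}$ is attained by the quotient of a polynomial ring in r+1 variables by a lexicographic ideal. By the normalized matching property, the Hilbert function of that quotient, divided by $\binom{p+r}p$, is nonincreasing in p.

### Passing to tensor powers

For s > 0 define
$$G(s)=\frac s{e^s-1}-\log(1-e^{-s}),\qquad\Psi(s)=(e^s-1)G(s).$$
Let $\Phi(z)=\sum h_iz^i=\prod_i(1-z^{d_i})/(1-z)$. Fix τ > 0, and put
$$z=e^{-\tau},\qquad \mu=\frac{z\Phi'(z)}{\Phi(z)},\qquad\eta=\log\Phi(z)+\tau\mu .$$
Thus μ is the mean of the probability distribution $h_iz^i/\Phi(z)$, and μ < c/2. We have $\mu=\sum\mu_i$ and $\eta=\sum\eta_i$, where
$$\mu_i=\frac1{e^\tau-1}-\frac{d_i}{e^{d_i\tau}-1},\qquad\eta_i=G(\tau)-G(d_i\tau).$$
Note that $\mu_i$ increases with $d_i$.

**Proposition 6.2.** *If a < μ and ℓ is not injective on $(A_K)_a$, then*
$$(\mu-a)\,\Psi(2\tau)\le\sum_{i=1}^n(2\eta_i-\log d_i).\tag{9}$$

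*Proof.* Every linear form of A kills a nonzero element of degree a. Taking tensor products of such elements, we see that every linear form of the complete intersection $A^{\otimes N}$ kills a nonzero element of degree Na.

Apply Lemma 6.1 to $A^{\otimes N}$ in degree Na. For the rest of this proof, h, H and S refer to $A^{\otimes N}$. Put $m=\lfloor N\mu\rfloor$ and $p=m-Na$, and let N → ∞.

We have $H_p\le z^{-m}\Phi(z)^N\le e^{N\eta}$. Since a < c/2, we also have $H_{Nc-Na}\ge\frac12(\dim A)^N$. Hence
$$\log S_p\le N(2\eta-\log\dim A)+\log2.\tag{10}$$

The sequence $h_i$ is a convolution of indicator functions of intervals, so it is log-concave. Thus $H_{p+1}/H_p\ge h_{m+1}/h_m$. The numbers $h_iz^i/\Phi(z)^N$ form the distribution of a sum of N independent, identically distributed variables with mean μ and span one. By the local central limit theorem, $h_{m+1}/h_m\to e^\tau$.

Fix $0<s<2\tau$ and put $r=\lfloor p(e^s-1)\rfloor$. For large N, Lemma 6.1 gives
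$$S_{p+1}/S_p>e^s\ge1+\frac r{p+1}.$$
By (8) and Stirling's formula,
$$\log S_p>\log\binom{p+r}p=N(\mu-a)\Psi(s)+o(N).$$
Compare this with (10), divide by N, and let N → ∞ and then s → 2τ. ∎

### The constant 1/10

Put $d=d_1$ and assume $a\le n(d-1)/10$. It suffices to find τ for which a < μ and (9) fails.

**The cases d = 2 and d = 3.** For d = 2 take z = 0.12. Then every $\mu_i>0.107$. Also $\eta_i<0.341<\frac12\log2$ if $d_i=2$, and $\eta_i<G(\tau)<0.42<\frac12\log 3$ otherwise.

For d = 3 take z = 0.18. Then every $\mu_i>0.201$. Also $\eta_i<0.54<\frac12\log3$ if $d_i=3$, and $\eta_i<G(\tau)<0.58<\frac12\log4$ otherwise.

In both cases a < μ and the right side of (9) is negative, so (9) fails.

**The case d ≥ 4.** Take $\tau=4/d\le1$. Put $\omega(u)=(u/\sinh u)^2$, so that $sG'(s)=-\omega(s/2)$.

*The right side of (9).* The function $2G(\tau)+\log\tau-G(2\tau)$ tends to $1+\log2$ as τ → 0. With $u=\tau/2\le\frac12$, its derivative multiplied by τ is
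$$1-\omega(u)(1+\tanh^2u)\le1-(1-u^2/3)(1+u^2/2)\le0 .$$
So this function is at most $1+\log 2$. Next, $2G(s)+\log s$ increases for s ≥ 4, because there $\omega(s/2)\le\omega(2)<\frac12$. Since $d_i\tau\ge4$, we obtain
$$\begin{aligned}2\eta_i-\log d_i&=\big(2G(\tau)+\log\tau\big)-\big(2G(d_i\tau)+\log(d_i\tau)\big)\\&\le G(2\tau)+1-\log2-2G(4)\ <\ G(2\tau)+0.121 .\end{aligned}\tag{11}$$

*The left side of (9).* We have
$$\frac1{e^\tau-1}-\frac1{e^{2\tau}-1}=\frac1{2\sinh\tau}\ge\frac1{2\tau}-\frac\tau{12},\qquad\frac1{e^4-1}<0.01866 .$$
These give
$$\mu_i-\frac{d-1}{10}\ge\frac1{e^{2\tau}-1}+d\,b(d),\qquad\text{where}\quad b(d)=0.00634+\frac1{10d}-\frac1{3d^2}>0 .$$
Hence a < μ, and
$$(\mu-a)\Psi(2\tau)\ge n\big(G(2\tau)+b(d)\cdot d\,\Psi(8/d)\big).\tag{12}$$

*Comparison.* The derivative $\Psi'(s)=\sum_{j\ge1}e^{-(j-1)s}/j$ is decreasing, and Ψ(s) → 0 as s → 0. So Ψ(s)/s is decreasing, and $d\,\Psi(8/d)$ increases with d. Also b(d) is a concave function of 1/d. Evaluating at the endpoints of each range therefore gives these lower bounds.

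| Range | b(d) | dΨ(8/d) | Product |
|---|---|---|---|
| 4 ≤ d ≤ 10 | 0.0105 | 11.7 | 0.122 |
| 10 ≤ d ≤ 30 | 0.0093 | 15.3 | 0.142 |
| d ≥ 30 | 0.0063 | 21.3 | 0.134 |

Every product exceeds 0.121. By (11) and (12), inequality (9) fails. This proves Theorem B. ∎
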